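\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\oU}{\overline{U}}
\newcommand{\oX}{\overline{X}}
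\newcommand{\oW}{\overline{W}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hV}{\widehat{V}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[An effective Shafarevich bound over bases of any dimension]
{An effective Shafarevich bound for canonically polarized families
over bases of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non-isotrivial smooth families of canonically polarized
$n$-folds of canonical volume $v$ over a curve of genus $g$ with $s$
punctures have at most $(2v)^{c(n)v(2g-2+s)}$ deformation types, with $c(n)$
effective. More generally, we prove the bound $(2v)^{c(n,m)vd}$ over a smooth
quasi-projective base of any dimension $m$, where $d$ is the degree of a
suitable compactification. This makes the finiteness theorem of Kov\'acs and
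Lieblich effective. In the logarithm of the bound, neither $v\log v$ nor $d$
can be replaced by a function of smaller order.
\end{abstract}

\maketitle

\section{Introduction}

Parshin \cite{P} and Arakelov \cite{Ar}, answering a question of Shafarevich,
proved that a fixed punctured curve carries finitely many non-isotrivial
smooth families of curves of a given genus at least two. The number of these
families was bounded uniformly by Caporaso \cite{Cap} and effectively by Heier
\cite{H04}. Families of higher dimensional manifolds need not be rigid, so one
counts their deformation types instead. We estimate this number when both the
fiber and the base have arbitrary dimension.

By a \emph{family} we mean a smooth projective morphism whose fibers $F$ are
connected and have ample canonical bundle. Let $N(U,n,v)$ be the largest
number of families over $U$, with $\dim F=n$ and $K_F^n=v$, no two of which
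have the same deformation type. Isotrivial families are included.

\begin{thm}\label{main}
Let $\oU$ be a smooth projective variety of dimension $m\ge1$, let
$S\subset\oU$ be a reduced divisor, possibly empty, and let
$U=\oU\setminus S$. Let $H$ be a very ample divisor of degree $d=H^m$ such
that $(K_{\oU}+S)\cdot H^{m-1}\le d$. Then
\[
 N(U,n,v)\le(2v)^{c(n,m)\,v\,d},
\]
where $c(n,m)$ is effectively computable from $n$ and $m$. In particular, if
$B$ is a smooth projective curve of genus $g$ and $S\subset B$ consists of $s$
points, with $2g-2+s>0$, then
\[
 N(B\setminus S,n,v)\le(2v)^{c(n)\,v\,(2g-2+s)}.
\]
\end{thm}

We use the notion of deformation type of \cite{HT}.

\begin{dfn}
Two families over $U$ have \emph{the same deformation type} if they are
isomorphic to the restrictions to $U\times\{t_1\}$ and $U\times\{t_2\}$ of
one family over $U\times T$, where $T$ is an irreducible quasi-projective
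variety.
\end{dfn}

Every smooth quasi-projective variety has a compactification as in the
theorem, since the condition on $H$ holds for large multiples of any ample
divisor. The statement for curves follows by taking
$d=2g+s+1\le4(2g-2+s)$. If $2g-2+s\le0$, all families are isotrivial
\cite{BV}. The following examples show that the orders of growth in $d$ and
in $v$ are both attained.

\begin{prop}\label{lower}
Fix $n\ge1$.

(1) If $p\ge5$ is prime, $v=n!\,2^n(p-2)$, and $S\subset\BP^1$ has $s\ge3$
points, then $N(\BP^1\setminus S,n,v)\ge p^{s-2}/168$.

(2) There is $c'(n)>0$ such that
$N(\BP^1\setminus\{0,1,\infty\},n,v)\ge v^{c'(n)v}$ for infinitely many $v$.

Both estimates hold for non-isotrivial families alone.
\end{prop}

Multiplying the base by $\BP^{m-1}$ gives such examples in every dimension,
with $d=ms$. We do not know whether $\log N$ reaches the order $dv\log v$ when
$d$ and $v$ tend to infinity together.

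The closest earlier result is the theorem of Heier and Takayama \cite{HT},
which builds on \cite{H13} and gives an effective bound $C(g,s,n,v)$ over
curves. For fixed $n$ and $v$, the logarithm of their constant has order
$((g+1)(g+s))^{n+4}\log(g+s)$. As a function of $v$, this logarithm grows at
least exponentially. Finiteness of the number of deformation types goes back
to Bedulev and Viehweg \cite{BV} over curves. Kov\'acs and Lieblich \cite{KL}
proved it over bases of any dimension, with a uniform but ineffective bound.
Later work includes Arakelov inequalities over higher dimensional bases
\cite{KT} and boundedness for other classes of fibers \cite{AT,Sh}. We are not
aware of an earlier effective count for $n,m\ge2$.

As in \cite{H13,HT}, we replace a family by a projective model of bounded
degree. Section \ref{models} does this with estimates that are linear in both
$v$ and $d$. General bounds for Chow varieties would then lose too much. The
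main point, proved in Section \ref{bounds}, is that the Chow forms of our
models lie on a variety of dimension $O(vd)$ and degree $(2v)^{O(vd)}$. For a
curve section of the model, this follows from the positivity of a direct image
on a Hurwitz space. The model is then rebuilt from its curve section order by
order, and only boundedly many orders contribute parameters. This last
principle is familiar from the theory of extensions of projective varieties
\cite{Lv}. When $m\ge2$, singular fibers can also appear in codimension two.
We handle them in Section \ref{proof} using the hyperbolicity of the moduli
stack.

All varieties are complex.

\section{Uniformly effective models}\label{models}

We keep the hypotheses of Theorem \ref{main}. Constants implied by $O(\ )$ are
always computable from $n$ and $m$. We often omit pull-backs of line bundles
from the notation.

\begin{notation}
(1) Fix $k=k(n)\ge2$ such that $jK_F$ is very ample for every $j\ge k$ and
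every canonically polarized $n$-fold $F$. One can take $k=O(n^{7/3})$
\cite{H02}. Put
\[
 r=2(n+m)+1,\quad k'=1+(n+m+2)k,\quad D=k^nv,\quad D'=k^{n-1}k'v.
\]

(2) Let $x,y:F\to\BP^r$ be embeddings by subsystems of $|kK_F|$ and
$|k'K_F|$. We regard $F$ as a subvariety of $\BP^r\times\BP^r$. Consider the
tuples of hyperplanes $(u_1,\dots,u_n,\lambda)$ for which
\[
 u_1\cdot x=\dots=u_n\cdot x=\lambda\cdot y=0
\]
has a solution on $F$. They form an irreducible hypersurface, whose equation
$P_F(u,\lambda)$ we call the \emph{Chow form} of $F$. It has degree $D'$ in
each $u_i$ and degree $D$ in $\lambda$. For general $u$ it is proportional to
$\prod_p\lambda\cdot y(p)$, where $p$ runs over the $D$ solutions of
$u_1\cdot x=\dots=u_n\cdot x=0$.
\end{notation}

By Kodaira vanishing, a line bundle numerically equivalent to
$K_{\oU}+(m+1)H$ is $0$-regular, hence globally generated. In particular
$S\cdot H^{m-1}\le(m+2)d$.

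\begin{setup}\label{test}
Let $B\subset\oU$ be the intersection of $m-1$ general members of $|H|$. Its
genus $g$ and the number $s=\#(B\cap S)$ satisfy $2g-2+s\le md$. Choose
general $u_1,\dots,u_n\in H^0(\oU,H)^{r+1}$ and embed
\[
 B\hookrightarrow Y:=\oU\times(\check\BP^r)^n,\qquad
 b\mapsto(b,u_1(b),\dots,u_n(b)).
\]
We call this a \emph{test curve}. Passing through a given point of $Y$ imposes
$\dim Y-1$ conditions on these choices. So a general test curve misses any
given closed subset of codimension at least two. Its normal bundle $\CN$ is an
extension of $H^{\oplus(m-1)}$ by $\bigoplus u_i^*T_{\check\BP^r}$. Hence
$\CN(-H)$ is nef.
\end{setup}

\begin{prop}\label{model}
Let $f:X\to U$ be a family. There are morphisms $x,y:X\to\BP^r$ which embed
every fiber as above, a line bundle $\Lambda_X$ on $\oU$ whose linear system
has no fixed component, and a form $P_X(u,\lambda)$ with coefficients in
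$H^0(\oU,\Lambda_X)$, such that the following hold.

(1) For every $t\in U$, the value $P_X(t)$ is a non-zero multiple of
$P_{X_t}$.

(2) The restriction of $P_X$ to a general test curve $B$, viewed as a form in
$\lambda$, is nowhere zero. It equals $\Nm_{C/B}(\lambda\cdot y)$ for a smooth
connected curve $C\subset B\times\BP^r$ of degree $D$ over $B$, where $y$ also
denotes the projection $C\to\BP^r$.

(3) The numbers $g(C)$, $\deg_Cy^*\CO(1)$ and $\Lambda_X\cdot H^{m-1}$ are
$O(vd)$.
\end{prop}

The second embedding $y$ is there to make $C$ smooth over the points of $S$ as
well. The numerical input is the next lemma.

\begin{lem}\label{sections}
Let $f:X_B\to B$ be a smooth projective compactification of a family over
$B\setminus S$, and let $\nu=1+(n+1)k$. Then
$h^0(X_B,\nu(K_{X_B}+3H))=O(vd)$.
\end{lem}

\begin{proof}
Add points to $S\cap B$ so that $s\ge3$. There is a cover $\tau:B'\to B$,
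\'etale outside $S$, over which the family has a semistable model
$f':X'\to B'$ that is smooth outside $S'=\tau^{-1}(S)$. The bundle
$f'_*\omega_{X'/B'}^\nu$ is nef \cite{Ka} and has rank at most $\nu^nv+n$. By
the Arakelov inequality of M\"oller, Viehweg and Zuo
\cite[Introduction and \S2]{MVZ}, its slope is at most
\[
 \tfrac{n\nu}2\deg(K_{B'}+S')=\tfrac{n\nu}2(2g-2+s)\deg\tau.
\]
Therefore
$\CE'=f'_*\omega^\nu_{X'/B'}\otimes\tau^*\CO(\nu(K_B+S+3H))$ is nef of degree
$O(vd)\deg\tau$. Let $\CE$ be the subsheaf of $f_*\CO(\nu(K_{X_B}+3H))$
generated by global sections. Pulling back pluricanonical forms gives an
injection $\tau^*\CE\to\CE'$. Since $\CE'$ is nef, $\deg\CE=O(vd)$. Finally
$h^0(\CE)\le\deg\CE+\rank\CE$, because $\CE$ contains a trivial subsheaf of
the same rank.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
(0) Let $\bar f:\oX\to\oU$ be a smooth projective compactification and put
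$L=k(K_{\oX}+(m+1)H)$. By Popa and Schnell \cite[Theorem 1.4]{PS}, the sheaf
$\bar f_*L$ is globally generated. Thus $H^0(\oX,L)\to H^0(X_t,kK_{X_t})$ is
onto for every $t\in U$. By a dimension count on secant lines, $r+1$ general
sections define a morphism $x:X\to\BP^r$ which embeds every fiber.

Let $Z$ be the normalization of the closure of $X$ in $\oU\times\BP^r$. The
bundle $A=H+\CO(1)$ is ample and globally generated on $Z$. Take a resolution
$\rho:\tX\to Z$ which dominates $\oX$ and is an isomorphism over $X$, and put
$\CK=\rho_*\omega_{\tX}$. By Grauert--Riemenschneider and Kawamata--Viehweg
vanishing, $H^i(Z,\CK(jA))=0$ for $i,j>0$. So $\CK((n+m+1)A)$ is $0$-regular
with respect to $A$, and hence globally generated. It follows that
$\mathfrak m_z\CK((n+m+2)A)$ is $0$-regular for every smooth point $z$ of $Z$.
The sections of $\CK((n+m+2)A)$ therefore separate points and tangent vectors
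of $Z_{\rm reg}$. We let $y:Z_{\rm reg}\to\BP^r$ be the injective immersion
given by $r+1$ general sections. On a fiber of $f$ we have $y^*\CO(1)=k'K$.

(1) The hypersurfaces $P_{X_t}=0$ sweep out a prime divisor in
$U\times(\check\BP^r)^{n+1}$. Let $P_X$ be the equation of its closure in
$\oU\times(\check\BP^r)^{n+1}$. This defines $\Lambda_X$. For $t\in U$ the
form $P_X(t)$ has the same zero set and multidegree as $P_{X_t}$, which gives
(1). Since the divisor is prime, the coefficients of $P_X$ have no common
component on $\oU$. For the same reason, the locus in $Y$ where $P_X$ vanishes
identically in $\lambda$ has codimension at least two.

(2) Let $C\subset\tX$ be cut out by the equations of $B$ and by the sections
$u_i\cdot x$ of $A$. By Bertini's theorem, $C$ is smooth and connected. Its
image in $Z$ misses the locus, of codimension at least two, where $Z$ is
singular or $\rho$ is not an isomorphism. So $y$ embeds $C$. The forms
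$P_X|_B$ and $\Nm_{C/B}(\lambda\cdot y)$ are nowhere zero and generically
proportional. This proves (2), and comparing degrees gives
\begin{equation}\label{degy}
 \Lambda_X\cdot H^{m-1}+nD'd=\deg_Cy^*\CO(1).
\end{equation}

(3) The preimages $\tX_B$ and $\oX_B$ of $B$ are smooth and birational to each
other. The curve $C$ is the intersection of $n$ general members of $|A|$ on
$\tX_B$. Repeated use of Kawamata--Viehweg vanishing shows that
\[
 H^0(\tX_B,K_{\tX_B}+(n+1)A)\to H^0(C,K_C+A)
\]
is onto. The divisor $H+L-A$ is effective on $\tX_B$, and
$L|_{\oX_B}=k(K_{\oX_B}+2H)$. Lemma \ref{sections} now yields
\[
 g(C)-1+A\cdot C\le h^0(\oX_B,\nu(K_{\oX_B}+3H))=O(vd).
\]
By adjunction, $\deg_Cy^*\CO(1)\le2g(C)-2+(m+2)A\cdot C$. Together with
\eqref{degy}, this gives (3).
\end{proof}

The next proof uses the polynomial method for few-distance sets \cite{DGS},
which was applied to integral lattices in \cite{RS}.

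\begin{lem}\label{NS}
The bundles $\Lambda_X$ lie in at most $(2v)^{O(d)}$ numerical classes.
\end{lem}

\begin{proof}
This is clear for $m=1$. Let $m\ge2$ and let $\Sigma\subset\oU$ be a general
surface section. Since $\Omega_\Sigma(2H)$ is globally generated, its second
Chern class is at most the square of its first. With the Hodge index theorem,
this gives
\[
 c_2(\Sigma)+2K_\Sigma H+4d\le(K_\Sigma+4H)^2\le(K_\Sigma H+4d)^2/d.
\]
As $K_\Sigma H=2g-2-d$ and $b_1(\Sigma)\le2g$, we get $b_2(\Sigma)=O(d)$. By
the Lefschetz theorem, the Picard number $\varrho$ of $\oU$ is $O(d)$.

Write $\langle\alpha,\beta\rangle=\alpha\cdot\beta\cdot H^{m-2}$. Our classes
have no fixed component and have degree $O(vd)$. By the Hodge index theorem,
all their products are integers in an interval $[0,\kappa]$ with
$\kappa=O(v^2d)$. Consider the classes with a given degree and a given square
$q$. For two distinct ones, $\langle\alpha-\beta,\alpha-\beta\rangle<0$, that
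is, $\langle\alpha,\beta\rangle>q$. Thus the polynomial
$\prod_{q<j\le\kappa}(\langle\alpha,\cdot\rangle-j)$ vanishes at all these
classes except $\alpha$. These polynomials are linearly independent, so their
number is at most $\binom{\varrho+\kappa}{\varrho}=(2v)^{O(d)}$. It remains to
sum over the $O(v^3d^2)$ values of the degree and the square.
\end{proof}

We next recover a manifold from its Chow form; compare \cite{Cat} for the
ordinary Chow form. Introduce $m+1$ further variables $\lambda'$. Let $\sV$ be
the space of forms $\Psi(\lambda',u_1,\dots,u_n,\lambda)$ of multidegree
$(1,D',\dots,D',D)$, so that $\dim\sV=(2v)^{O(1)}$. Define a subscheme
$F_\Psi\subset\BP^r\times\BP^r$ by the equations
\[
 \Psi(\lambda',\Xi_1x,\dots,\Xi_nx,\Xi_0y)=0
\]
for all $\lambda'$ and all skew-symmetric matrices $\Xi_i$.

\begin{lem}\label{recover}
(1) If $\Psi=(\lambda'\cdot\sigma)P_F$ with $0\ne\sigma\in\BC^{m+1}$, then
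$F_\Psi=F$ as schemes.

(2) The schemes $F_\Psi$ have at most $(2v)^{O(1)}$ Hilbert polynomials with
respect to $\CO(1,1)$. Fix one of them, and call $\Psi\ne0$ \emph{good} if
$F_\Psi$ has this polynomial and all its tangent spaces have dimension at most
$n$. There are homogeneous polynomials $I_i,\Delta_j$ on $\sV$, of a common
degree $\delta=(2v)^{O(1)}$, such that $\Psi$ is good if and only if all
$I_i(\Psi)$ vanish and some $\Delta_j(\Psi)$ does not.
\end{lem}

\begin{proof}
(1) The vector $\Xi x$ ranges over all linear forms vanishing at $x$, so
$F\subset F_\Psi$. Let $(x_0,y_0)\notin F$. General hyperplanes $u_i$ through
$x_0$ cut $F$ in finitely many points, none of which has $y=y_0$. A general
$\lambda$ through $y_0$ avoids them all. Hence $(x_0,y_0)\notin F_\Psi$.

Now let $p\in F$. Take $u_i$ general through $x(p)$ and $\lambda$ general
through $y(p)$. Near $(u,\lambda)$, the form $P_F$ is a unit times
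$\lambda\cdot y(p(u))$, where $p(u)$ is the intersection point near $p$. A
tangent vector $(\dot x,\dot y)$ to $F_\Psi$ at $p$ therefore satisfies
$\lambda\cdot(dy(\dot p)-\dot y)=0$, where $\dot p\in T_pF$ is determined by
the equations $u_i\cdot(dx(\dot p)-\dot x)=0$. Varying $\lambda$ gives
$\dot y=dy(\dot p)$, so $\dot p$ does not depend on $u$. Varying $u$ then
gives $\dot x=dx(\dot p)$. Thus $F_\Psi$ and the smooth variety $F$ have the
same points and the same tangent spaces, and they are equal.

(2) In the Segre space $\BP^R$, with $R=O(1)$, the scheme $F_\Psi$ is defined
by the Segre quadrics and by forms of some degree $a=O(v)$ whose coefficients
are linear in $\Psi$. The ideal they generate is $\ell$-regular for
$\ell=(2a)^{2^R}$ \cite[\S3]{BM}. Fixing the Hilbert polynomial therefore
means fixing the dimension of this ideal in the degrees
$\ell,\dots,\ell+R$. These dimensions are ranks of matrices with $(2v)^{O(1)}$
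rows.

The condition on tangent spaces says that the generators and the
$(R-n)$-minors of their Jacobian matrix have no common zero. By Macaulay's
theorem, this holds exactly when they generate all forms of a suitable degree
$O(v)$. This is one more rank condition of the same size. In all these
matrices, each column is homogeneous of degree $O(1)$ in $\Psi$. So we can
take minors for the $I_i$ and products of minors for the $\Delta_j$.
Multiplying by monomials makes the degrees equal.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The \emph{degree} of a closed subset of an affine space is the sum of the
degrees of all its irreducible components. We call a closed set \emph{small}
if it has dimension $O(vd)$ and degree $(2v)^{O(vd)}$. Passing to the closure
of a linear projection does not increase the degree. Cutting $V$ by any number
of equations of degree at most $\delta$ multiplies its degree by at most
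$\delta^{\dim V}$ \cite[Proposition 2.3]{HS}. Hence smallness is preserved by
projections and by equations of degree $(2v)^{O(1)}$.

Let $\CF$ be a finite set of families over $U$ with invariants $n,v$. It
suffices to divide $\CF$ into $(2v)^{O(vd)}$ parts so that any two members of
a part have the same deformation type. We make several such divisions and pass
to one part each time.

Choose a model for each $X\in\CF$ by Proposition \ref{model}. By Lemma
\ref{NS} we may assume that all $\Lambda_X$ are numerically equivalent to one
bundle $\Lambda_0$. Put $\Lambda=\Lambda_0+K_{\oU}+(m+1)H$. The bundle
$\Lambda-\Lambda_X$ is globally generated, so it has sections
$\sigma=(\sigma_0,\dots,\sigma_m)$ without common zero. Set
\[
 \Psi_X=(\lambda'\cdot\sigma)P_X\ \in\ \sE:=H^0(\oU,\Lambda)\otimes\sV.
\]
We postpone the proof of the following key estimate to Section \ref{bounds}.

\begin{thm}\label{key}
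The forms $\Psi_X$, $X\in\CF$, lie in a small closed subset of $\sE$.
\end{thm}

By Lemma \ref{recover} we may assume that all fibers of all $X\in\CF$ have the
same Hilbert polynomial. Then $\Psi_X(t)$ is good for every $t\in U$. The
greatest common divisor $E$ of the sections $\Delta_j(\Psi_X)$ of
$\delta\Lambda$ is supported on $S$ and has degree at most $(2v)^{O(1)}d$.
Since $S$ has $O(d)$ components, there are only $(2v)^{O(d)}$ such divisors.
So we may assume that $E$ is the same for all $X$.

On the set given by Theorem \ref{key}, impose the conditions that
$I_i(\Psi)=0$ on $\oU$ and that $\Delta_j(\Psi)$ is divisible by the equation
$s_E$ of $E$, for all $i,j$. These are equations of degree $\delta$ in $\Psi$.
The resulting set is small, and we may assume that all $\Psi_X$ lie in one of
its irreducible components $V$.

For $\Psi\in V$, let $Z_\Psi\subset\oU$ be the common zero set of the sections
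$\Delta_j(\Psi)/s_E$. The set
\[
 V^\circ=\{\Psi\in V:\operatorname{codim}Z_\Psi\ge2\}
\]
is open and contains every $\Psi_X$. Moreover, $Z_{\Psi_X}\cap U=\emptyset$.
Over the irreducible variety
\[
 \Omega=\{(t,\Psi)\in U\times V^\circ:t\notin Z_\Psi\}
\]
the schemes $F_{\Psi(t)}$ have constant Hilbert polynomial, so they are the
fibers of a flat morphism. Some fiber is a smooth connected $n$-fold. Hence
the total space is irreducible and all fibers have pure dimension $n$. By the
condition on tangent spaces, they are all smooth. Connectedness and the
numerical equivalence $\CO(1,1)\equiv(k+k')K$ pass from one fiber to all. We
thus have a family over $\Omega$, and its restriction to $U\times\{\Psi_X\}$
is $X$.

If $m=1$, then $\Omega=U\times V^\circ$, and the theorem is proved.

From now on let $m\ge2$. Let $\mu:\Omega\to M$ be the map to the coarse moduli
space, and let $\mu_\Psi=\mu(\cdot,\Psi)$, regarded as a rational map on $U$.
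We use the Kobayashi hyperbolicity of the moduli stack of canonically
polarized manifolds (Schumacher \cite{Sc}, building on To and Yeung \cite{TY};
see also \cite{De}). It says that the pseudo-distance on $M$ defined by chains
of discs carrying holomorphic families is a distance. Step (1) below is the
rigidity argument of \cite{JLSZ}.

\begin{lem}\label{separate}
After shrinking $V^\circ$ to an open subset which still contains all $\Psi_X$,
there is a linear map $\ev:\sE\to\BA^p$, with $p=(2v)^{O(1)}$, such that
$\ev\Psi=\ev\Psi'$ implies $\mu_\Psi=\mu_{\Psi'}$ for $\Psi,\Psi'\in V^\circ$.
\end{lem}

\begin{proof}
(1) Consider a family over a product $B'\times T$ of smooth connected
algebraic curves, whose moduli map sends $\{b\}\times T$ to a point $o$. We
claim that the moduli map is constant along $T$. Take a relatively compact
neighborhood of $o$ that embeds in a ball. The Kobayashi distance is
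continuous, being dominated locally by that of a Kuranishi space. So the
boundary of the neighborhood has positive distance from $o$. Hence the
neighborhood contains the image of $\{t\}\times T$ for all $t$ near $b$.
Bounded holomorphic functions on $T$ are constant. The claim follows for these
$t$, and then for all $t$ by Zariski density.

(2) Fix $b\in U$ and shrink $V^\circ$ so that $b\notin Z_\Psi$. Let
$T\to V^\circ$ be a smooth connected curve on which $\Psi(b)$ is constant.
Given $\Psi_0\in T$ and $t\in U\setminus Z_{\Psi_0}$, choose a complete
irreducible curve in $\oU$ through $b$ and $t$ which misses $Z_{\Psi_0}$. It
misses $Z_\Psi$ for all $\Psi$ in a dense open subset of $T$. By (1),
$\mu(t,\Psi)$ is independent of $\Psi\in T$ wherever it is defined. Thus
$\mu_\Psi$ is constant on every irreducible component of every fiber of the
map $V^\circ\to\sV$, $\Psi\mapsto\Psi(b)$.

(3) Some constructible set $V'\subset V^\circ$ of dimension at most $\dim\sV$
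meets all these components. To find it, pick a closed point on each component
of the generic fiber, spread out, and use noetherian induction on the image.

Say that $t\in U$ separates $\Psi$ and $\Psi'$ if $\mu(t,\Psi)$ and
$\mu(t,\Psi')$ are defined and distinct. This is an open condition. Each pair
with $\mu_\Psi\ne\mu_{\Psi'}$ is separated by a general $t$. As we choose
general points $b_1,b_2,\dots$ of $U$, the dimension of the set of such pairs
in $V'\times V'$ that are not yet separated drops at every step. So
$2\dim\sV+1$ points separate them all. Shrink $V^\circ$ so that no $Z_\Psi$
contains one of these points, and put $\ev\Psi=(\Psi(b_i))_i$. By (2), every
$\mu_\Psi$ is represented in $V'$, and the lemma follows.
\end{proof}

A point of $U\cap Z_\Psi$ may be a defect of the embedding only. For this
reason we use $m+1$ embeddings at once. Let
\begin{align*}
 \hV&=\{(\Psi_0,\dots,\Psi_m)\in V^{m+1}:\ev\Psi_0=\dots=\ev\Psi_m\},\\
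 \CA&=\{(\Psi_0,\dots,\Psi_m)\in\hV:
       U\cap Z_{\Psi_0}\cap\dots\cap Z_{\Psi_m}=\emptyset\}.
\end{align*}
The set $\hV$ is small, and $\CA$ is constructible.

\begin{lem}\label{cut}
There is $\Theta=(2vd)^{O(1)}$ with the following property. If $W\subset\hV$
is closed and irreducible and $\CA\cap W$ is not dense in $W$, then
$\CA\cap W$ lies in a closed set $W'\subsetneq W$ with
$\deg W'\le\Theta\deg W$.
\end{lem}

\begin{proof}
If $G$ is an effective divisor of degree $a$ on $\oU$, then $aH-G$ is globally
generated. Indeed, for a general linear projection $\pi:\oU\to\BP^m$, the
effective divisor $\pi^*\pi_*G-G$ misses a given point. We apply this to
$G\in|\Lambda|$.

Let $\oW$ be the projective closure of $W$, and $w=\dim W$. In its Segre
embedding, $\oW\times\oU$ has degree $\binom{w+m}md\deg W$. By the first
paragraph, the common zero set of all $\Delta_j(\Psi_i)$ in $W\times\oU$ is
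cut out by hypersurfaces of degree $(2vd)^{O(1)}$. By assumption, one of its
components dominates $W$ and is not contained in $W\times S$. This component
has codimension at most $m$, hence degree at most $(2vd)^{O(1)}\deg W$.
Cutting its closure by general members of $|H|$, we obtain an irreducible
variety $Z'$ of dimension $w$ and no larger degree, which maps onto $\oW$ and
is not contained in $\oW\times S$.

All points of $Z'$ above $\CA\cap W$ lie over $S$. Intersect $Z'$ with a
hypersurface of degree $O(d)$ which contains $\oW\times S$ but not $Z'$. The
projection of this intersection to $\oW$ gives $W'$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
(1) Form a forest whose roots are the irreducible components of $\hV$. A node
$W$ is \emph{terminal} if $\CA\cap W$ is dense in $W$. Otherwise its children
are the components of $W'$. There are at most $\Theta^j\deg\hV$ nodes of depth
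$j$.

Let $X\in\CF$ and $\widehat\Psi_X=(\Psi_X,\dots,\Psi_X)\in\CA$. Among the
irreducible components through $\Psi_X$ of the fiber of $\ev|_V$, let $\Phi$
have maximal dimension. For each $t\in U$, the condition $t\in Z_\Psi$ defines
a proper closed subset of $\Phi$, since it fails at $\Psi_X$. As $\dim U=m$, a
general point of $\Phi^{m+1}$ lies in $\CA$. Consequently, a non-terminal node
containing $\Phi^{m+1}$ has a child containing $\Phi^{m+1}$. On the other
hand, $\hV$ has dimension at most $\dim\Phi^{m+1}+p$ at $\widehat\Psi_X$. So
$\widehat\Psi_X$ lies in a terminal node of depth at most
$\ell=\min\{p,\dim\hV\}$.

If $d\le p^2$, then $\Theta=(2v)^{O(1)}$ and $\ell=O(vd)$. If $d>p^2$, then
$\ell\log\Theta=O(\sqrt d\log(2vd))=O(vd)$. In both cases there are at most
$(2v)^{O(vd)}$ nodes of depth at most $\ell$. We may therefore assume that all
$\widehat\Psi_X$ lie in one terminal node.

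(2) Let $X,X'\in\CF$. The set $\CA\cap(V^\circ)^{m+1}$ contains
$\widehat\Psi_X$, $\widehat\Psi_{X'}$ and a dense open subset of this node. So
there is a smooth connected curve $T\to\CA\cap(V^\circ)^{m+1}$ whose image
contains both points. The $m+1$ coordinates give families $\CX_i$ over open
sets $\Omega_i$ which cover $U\times T$. Each $\Omega_i$ has a complement of
codimension at least two. By Lemma \ref{separate}, these families have
isomorphic fibers on the overlaps.

We extend $\CX_0$ as in the purity lemma of \cite{AV}. The scheme
$\operatorname{Isom}(\CX_0,\CX_i)$ is finite, unramified and surjective over
the smooth variety $\Omega_0\cap\Omega_i$. A dominating component, with its
reduced structure, is thus a finite \'etale cover. By purity of the branch
locus, it extends to a finite \'etale cover of $\Omega_i$. On this cover,
$\CX_i$ extends $\CX_0$. An isomorphism of families over a dense open subset
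of a normal base extends uniquely, because $\operatorname{Isom}$ is finite.
Hence these \'etale local extensions descend, with their canonical
polarizations, to a family over $U\times T$. It restricts to $X$ and to $X'$,
as required.
\end{proof}

\section{Effective bounds on Chow forms}\label{bounds}

This section proves Theorem \ref{key}. Fix a test curve $B\subset Y$ which is
general for all $X\in\CF$. Let $\CL=\Lambda\boxtimes\CO(D',\dots,D')$ on $Y$,
and let $\sS$ be the space of forms of degree $D+1$ in $(\lambda,\lambda')$.
Then $\sE\subset H^0(Y,\CL)\otimes\sS$, and $\deg\CL|_B=O(vd)$ by
\eqref{degy}.

On a smooth connected projective curve, let $\CE$ be a bundle whose dual is
nef and let $J$ be a line bundle. A non-zero section of $\CE\otimes J$
vanishes at no more than $\deg J$ points. Hence
\begin{equation}\label{h0}
 h^0(\CE\otimes J)\le\rank\CE\cdot\max\{0,\deg J+1\}.
\end{equation}
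Choose a splitting $\sE=\sE_0\oplus\dots\oplus\sE_q$ of the filtration by the
order of vanishing along $B$. The space $\sE_j$ injects into
$H^0(B,\Sym^j\CN^*\otimes\CL)\otimes\sS$. Since $\CN(-H)$ is nef, \eqref{h0}
gives
\begin{equation}\label{size}
 q=O(v),\qquad\dim\sE\le(2v)^{O(1)}d.
\end{equation}
It is essential here that the second bound is linear in $d$.

\subsection{The bound on triangular systems}

\begin{lem}\label{tri}
Let $V_0$ be a closed subset of an affine space, with $\dim V_0\le e$. For
$1\le j\le q$, let $z_j$ be a block of $N_j$ variables of weight $j$, and put
$N=\sum N_j$. Consider systems of polynomial equations
\[
 A_j(z_0)z_j+b_j(z_0,\dots,z_{j-1})=0\qquad(1\le j\le q),
\]
where the $j$-th system has degree at most $\delta\ge1$ in $z_0$ and weighted
degree at most $j$ in the other variables. Take a finite set of solutions,
each with $z_0\in V_0$ and $\sum_j\dim\ker A_j(z_0)\le e$. Then this set lies
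in a closed set of dimension at most $2e$ and degree at most
\[
 (q+1)^{3e}\delta^e\binom{N+e}{e}\deg V_0.
\]
\end{lem}

\begin{proof}
We may assume that $V_0$ is irreducible, of dimension $a$. At the cost of a
factor $(q+1)^e$, we may also assume that $e_j=\dim\ker A_j(z_0)$ is the same
for all the given solutions. Replace the $j$-th system by $N_j-e_j$ general
linear combinations of its equations. The new matrices $A_j$ are surjective on
an open subset of $V_0$ containing the given points. Over this subset the
solutions form a tower of affine bundles. Its closure $V_1$ is irreducible of
dimension $a'=a+\sum e_j\le2e$.

Adding $a'$ general affine linear equations gives a system with at least
$\deg V_1$ isolated solutions. Substitute
$z_{j,i}=\zeta_{j,i}^{\,j}+\gamma_{j,i}$ for $j\ge1$, with general constants
$\gamma_{j,i}$. The number of these isolated solutions is multiplied by
$\prod j^{N_j}$. On $\overline V_0\times\BP^N$ we now have $N_j-e_j$ equations
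of bidegree $(\delta,j)$ for each $j$, and $a'$ equations of bidegree $(1,q)$.
Let $\xi_1,\xi_2$ be the two hyperplane classes. B\'ezout's inequality
\cite[\S12.2]{Fu} gives
\begin{align*}
 \prod_jj^{N_j}\cdot\deg V_1
 &\le\prod_jj^{N_j-e_j}\cdot q^{a'}\,(\delta\xi_1+\xi_2)^{N+a}\\
 &\le\prod_jj^{N_j}\cdot q^{2e}\delta^a\binom{N+a}{a}\deg V_0.\qedhere
\end{align*}
\end{proof}

We will take $e$ to be a constant multiple of $vd$, with $N\le(2v)^{O(1)}d$
and $q,\delta\le(2v)^{O(1)}$. Since $\binom{N+e}e\le(3+3N/e)^e$, the lemma
then produces a small set from a small set.

\subsection{The bound on curve sections}

\begin{prop}\label{curves}
The components in $\sE_0$ of the forms $\Psi_X$ lie in a small closed set.
\end{prop}

\begin{proof}
(1) We may assume that the covers $\pi:C\to B$ of Proposition \ref{model} have
branch divisors of the same degree $\beta=O(vd)$. Fix a line bundle $J_1$ on
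$B$ of degree $\beta+2g+1$. Fix another line bundle $J$, of degree $O(d)$,
such that $D\deg J\ge\deg_Cy^*\CO(1)+2$ for all $X\in\CF$.

Consider all triples $(C,R,\eta)$ of the following kind. The curve $C$ is a
smooth connected cover of $B$ of degree $D$, with branch divisor
$\mathfrak b$ of degree $\beta$. The section $R\in H^0(B,J_1)$ is non-zero and
satisfies $\operatorname{div}R\ge\mathfrak b$. Finally,
$\eta\in H^0(C,K_C+J)^{r+1}$. The entries of $\eta$ are rational sections of
$\pi^*(K_B+J)$ with poles bounded by the ramification divisor. Hence
\[
 Q=R\cdot\Nm_{C/B}(\lambda\cdot\eta)
\]
is a form in $\lambda$ with coefficients in the fixed space
$H^0(B,J_1+D(K_B+J))$. We first show that the pairs $(R,Q)$ lie in a small
set.

(2) Fix $b_0\in B$. By splitting and moving its branch points, deform $C$ to a
simply branched cover which is unramified over $b_0$. Both $R$ and $\eta$
follow the deformation, because $H^1(B,J_1-\mathfrak b)=0$ and
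$H^1(C,K_C+J)=0$. Moreover, $J_1-\mathfrak b$ is very ample. So it suffices to
treat triples in which $R$ has simple zeros and $R(b_0)\ne0$.

The pairs $(C,R)$ of this kind, with a numbering of the sheets over $b_0$,
form a finite unramified cover of a Zariski open subset of $H^0(B,J_1)$. This
Hurwitz space carries a universal curve. Counting monodromy representations
bounds its covering degree by
\[
 (D!)^{2g}D^{2\deg J_1}=(2v)^{O(vd)}.
\]
Let $\CH$ be a connected component and $\varepsilon$ its covering degree. Let
$\CW$ be the bundle on $\CH$ with fibers $H^0(C,K_C+J)^{r+1}$. The numbers
$a=\dim\CH$ and $w=\rank\CW$ are $O(vd)$.

(3) Give $J$ a metric of positive curvature and $\CW$ the resulting $L^2$
metric. By Berndtsson's theorem \cite[Theorem 1.2]{Be}, $\CW$ is Nakano
semipositive. Thus $\log\|\phi\|$ is plurisubharmonic for every holomorphic
section $\phi$ of a symmetric power of $\CW^*$.

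Fix metrics on $B$ and $J_1$. Away from the branch points, the inequality of
arithmetic and geometric means gives
\[
 |Q(t,\lambda)|^{2/D}\le
 |R(t)|^{2/D}\sum_{p\in\pi^{-1}(t)}|\lambda\cdot\eta(p)|^2.
\]
Integrate over $B$ and take the supremum over unit vectors $\lambda$. Since
$Q$ and $R$ lie in fixed finite dimensional spaces, we obtain
\[
 \|Q\|\le\mathrm{const}\cdot\|R\|\,\|\eta\|^D
\]
uniformly on $\CW$. The value of the constant will play no role.

A polynomial of degree at most $\ell$ in $(R,Q)$ therefore pulls back to a sum
$\sum_{j\le\ell}\phi_j$, where $\phi_j$ is a holomorphic section of
$\Sym^{Dj}\CW^*$ with $\|\phi_j\|\le\mathrm{const}\cdot(1+\|R\|)^\ell$. We
claim that such a section is determined by its $\ell$-jets at the
$\varepsilon$ points over a fixed $R_0$. Indeed, the sum of $\log\|\phi_j\|$
over the sheets extends to a plurisubharmonic function on $H^0(B,J_1)$, which
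is bounded by $\varepsilon\ell\log(1+\|R\|)+\mathrm{const}$. Unless
$\phi_j=0$, its Lelong number at $R_0$ is at most $\varepsilon\ell$. If all
the jets vanish, this number is at least $\varepsilon(\ell+1)$. The claim
follows.

(4) Let $V_\CH$ be the Zariski closure of the image of $\CW$ under $(R,Q)$. By
(3), its affine Hilbert function is at most
\[
 \varepsilon\binom{D\ell+w}{w}\binom{\ell+a}{a}.
\]
The map $(R,Q)$ has finite fibers on the non-empty open set where $\eta$ has
no base point. To see this, note that $R$ determines $C$ up to finitely many
choices, and that $\lambda\cdot\eta$ is a linear factor of $Q$ over $\BC(C)$.
This factor determines $\eta$ up to a constant, and $Q$ fixes the $D$-th power
of the constant. Hence $\dim V_\CH=a+w$. Letting $\ell\to\infty$ gives
\[
 \deg V_\CH\le\varepsilon D^w\binom{a+w}{a}.
\]
So the union of all $V_\CH$ is small.

(5) Let $X\in\CF$, with its curve $C$. By the choice of $J$, the bundle
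$K_C+J-y^*\CO(1)$ has a section $\theta\ne0$. Take $\eta=\theta y$ and any
allowed $R$. Then $Q\ne0$, and $Q$ is proportional to $P_X|_B$ over $\BC(B)$.
The component $z\in\sE_0$ of $\Psi_X$, which we identify with $\Psi_X|_B$,
therefore satisfies
\[
 z(\lambda',\lambda)\,Q(\tilde\lambda)=z(\lambda',\tilde\lambda)\,Q(\lambda)
 \quad\text{for all }\lambda',\lambda,\tilde\lambda.
\]
These equations are bilinear in $Q$ and $z$. For fixed $Q\ne0$, a solution is
determined by $z(\cdot,\tilde\lambda)$ for one $\tilde\lambda$ with
$Q(\tilde\lambda)\ne0$. So the solution space has dimension at most
$(m+1)h^0(B,\CL)=O(vd)$. Apply Lemma \ref{tri} with one block of unknowns, and
project to $\sE_0$.
\end{proof}

\subsection{The bound on infinitesimal extensions}

Every value of $\Psi_X$ on $Y$ is a product of linear forms in
$(\lambda,\lambda')$. We need equations for this property which have the
correct linearization.

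\begin{lem}\label{split}
There is a set $\mathcal G$ of homogeneous polynomials of degree $O(v)$ on
$\sS$, vanishing on all products of linear forms, with the following property.
Let $P=\ell_0\cdots\ell_D$ with pairwise non-proportional factors, and suppose
that $dG_P(\dot P)=0$ for all $G\in\mathcal G$. Then
$\dot P/P=\sum\dot\ell_i/\ell_i$ for some linear forms $\dot\ell_i$.
\end{lem}

\begin{proof}
For constant vectors $a,b$, write directional derivatives as subscripts and
put
\[
 \mathrm{II}_{ab}(P)=P_a^2P_{bb}-2P_aP_bP_{ab}+P_b^2P_{aa}.
\]
This is the second fundamental form of $P=0$ evaluated on $P_ab-P_ba$. It
satisfies $\mathrm{II}_{ab}(hP)\equiv h^3\,\mathrm{II}_{ab}(P)\pmod P$ for
every function $h$. In particular, $P$ divides $\mathrm{II}_{ab}(P)$ when $P$
is a product of distinct linear forms.

For constant vectors $p,c$, divide $\mathrm{II}_{ab}(P)(p+tc)$ by $P(p+tc)$ as
polynomials in $t$, and multiply the remainder by $P(c)^{2D}$. The
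coefficients of the result are homogeneous polynomials of degree $2D+3$ in
$P$. Let $\mathcal G$ consist of all of them. By continuity, they vanish on
all products of linear forms.

Under the hypothesis of the lemma, $P_\epsilon=P+\epsilon\dot P$ divides
$\mathrm{II}_{ab}(P_\epsilon)$ over $\BC[\epsilon]/(\epsilon^2)$. Take
$\ell_i$ as one of the linear coordinates. Near a general point of
$\ell_i=0$, the form $P_\epsilon$ is a unit times $\ell_i+\epsilon\varphi$.
Here $\varphi$ is the restriction of $\ell_i\dot P/P$ to $\ell_i=0$, viewed as
a function of the other coordinates. Let $a$ be the coordinate vector dual to
$\ell_i$ and let $b$ be tangent to $\ell_i=0$. Then
$\mathrm{II}_{ab}(\ell_i+\epsilon\varphi)=\epsilon\varphi_{bb}$, so
$\varphi_{bb}=0$. Being homogeneous of degree one, $\varphi$ is a linear form
$\dot\ell_i$. Now $\dot P-P\sum\dot\ell_i/\ell_i$ vanishes on all the
hyperplanes, so it is a constant multiple of $P$. We absorb this multiple into
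$\dot\ell_0$.
\end{proof}

Fix $X\in\CF$ and write $\Psi=\Psi_X|_B$. Let $\CT\subset\CL|_B\otimes\sS$ be
the subsheaf annihilated by all $dG_\Psi$, $G\in\mathcal G$.

\begin{lem}\label{kernel}
We have $\sum_{j\ge1}h^0(B,\CT\otimes\Sym^j\CN^*)=O(vd)$.
\end{lem}

\begin{proof}
(1) Let $\Gamma=C\sqcup B$, with its map $\pi:\Gamma\to B$ of degree $D+1$.
Let $\psi:\Gamma\to\BP=\BP^{r+m+1}$ be given by $y$ on $C$ and by $\sigma$ on
$B$, with values in complementary linear subspaces. Then $(\pi,\psi)$ is a
closed embedding, and $\Psi$ is the norm of the linear form defined by $\psi$.
We claim that there is an exact sequence
\begin{equation}\label{seq}
 0\to\CO_B\xrightarrow{\ \Psi\ }\CT\to
 \pi_*(\psi^*T_\BP\otimes\omega_{\Gamma/B}).
\end{equation}
By Lemma \ref{split}, a local section $\dot\Psi$ of $\CT$ determines the forms
$\dot\ell_i$ modulo $\ell_i$ over the generic point. These define a rational
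section of $\psi^*T_\BP$. It is zero exactly when $\dot\Psi$ is a multiple of
$\Psi$, and the multiplier is regular since $\Psi$ is nowhere zero. It remains
to bound the poles of this rational section.

Fix $b\in B$. Choose affine coordinates on $\BP$ in which
$\psi=(1,w_1,w_2,\dots)$ is regular near $\pi^{-1}(b)$, and call the dual
variables $t_0,t_1,\dots$. Then $\Psi$ is a unit times $\Nm(t_0+w)$, where
$w=\sum_{i\ge1}t_iw_i$. If the rational section has components $\dot w_i$ and
$\dot w=\sum t_i\dot w_i$, then
\[
 \frac{\dot\Psi}{\Psi}=\gamma+\Tr\frac{\dot w}{t_0+w}
\]
for a function $\gamma$ on $B$. Expanding in powers of $1/t_0$ shows that
$\Tr(w^j\dot w)$ is regular at $b$ for all $j\ge0$.

Now give $t_1,t_2,\dots$ general constant values. The scheme $\pi^{-1}(b)$ is
curvilinear and is embedded by $\psi$, so $w$ embeds it in $\BA^1$. By
Nakayama's lemma, $w$ generates the algebra $\pi_*\CO_\Gamma$ at $b$. Hence
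$\dot w$ lies in the inverse different $\omega_{\Gamma/B}$. As this holds for
general $t_1,t_2,\dots$, it holds for every $\dot w_i$. This proves
\eqref{seq}.

(2) For $j\ge1$ we have $h^0(\Sym^j\CN^*)=0$. The bundle $\Omega_\BP(2)$ is
globally generated, so
\[
 \pi^*\Sym^j(\CN^*(H))\otimes\psi^*T_\BP(-2)
\]
has nef dual. We apply \eqref{h0} to it, with the line bundle
$\psi^*\CO(2)+\omega_{\Gamma/B}-jH$. This line bundle has degree $O(vd)-jDd$
on $C$ by Proposition \ref{model}(3), and degree $O(d)-jd$ on $B$. Since
$D\ge v$, only $j=O(1)$ contribute. For these $j$ the rank is $O(1)$, so each
contributes $O(vd)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Write an element of $\sE$ as $z_0+\dots+z_q$ with $z_j\in\sE_j$. Near one
point of $B$, trivialize $\CL$ and choose coordinates $(t,w)$ on $Y$ with
$B=\{w=0\}$. Every $\Psi_X$ satisfies $G(z_0+\dots+z_q)=0$ on $Y$ for all
$G\in\mathcal G$. Take the Taylor coefficients of these identities which have
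order $j$ in $w$. Since $z_i$ vanishes to order $i$ along $B$, they form a
system
\[
 A_j(z_0)z_j+b_j(z_0,\dots,z_{j-1})=0
\]
of degree $O(v)$ in $z_0$ and of weighted degree at most $j$ in the other
variables. Finitely many of these equations span the rest.

The operator $A_j(z_0)$ applies the differentials $dG_{z_0|_B}$ to the leading
term of $z_j$. At $\Psi_X$, its kernel thus injects into
$H^0(B,\CT\otimes\Sym^j\CN^*)$. By Lemma \ref{kernel}, the dimensions of these
kernels add up to $O(vd)$. Now Lemma \ref{tri}, Proposition \ref{curves} and
\eqref{size} give the theorem.
\end{proof}

\section{Lower bounds}

\begin{proof}[Proof of Proposition \ref{lower}]
(0) We construct non-isotrivial families of curves $F$ of genus at least three
and multiply them by $n-1$ copies of a fixed curve of genus two. The resulting
volume is $n!\,2^{n-1}\deg K_F$. A deformation preserves the outer monodromy
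on the fundamental group of the fiber. Every automorphism of this group
preserves the factor $\pi_1(F)$. So a deformation preserves the monodromy of
the family of curves, up to conjugation in the extended mapping class group.
A non-isotrivial family of curves is determined by its monodromy in the
mapping class group \cite{IS}. Hence at most two isomorphism classes of our
families of curves give the same deformation type.

(1) We may assume $0,1,\infty\in S$. The curves $w^p=z(z-1)(z-t)$ form a
non-isotrivial family of genus $p-1$. Twisting by the homomorphisms from
$\pi_1(\BP^1\setminus S)$ to the group of $p$-th roots of unity gives
$p^{s-1}$ cocycles with values in the automorphism group of the geometric
generic fiber. This group has order less than $84p$, which also bounds the
size of a cohomology class. We get at least $p^{s-2}/84$ isomorphism classes.

(2) Let $\ell$ be a large odd integer. Consider covers $\beta:C\to\BP^1$ of
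degree $\ell$ which are unramified outside $\{0,1,\infty\}$ and totally
ramified over $0$ and $\infty$. We have $g(C)\ge2$ unless the monodromy over
$1$ is a product of at most two transpositions. So there are at least
$((\ell-1)!-\ell^4)/\ell$ such covers with $g(C)\ge2$.

For each of them, the double covers $w^2=\beta-t$ of $C$ form a family over
$\BP^1\setminus\{0,1,\infty\}$ with $\ell\le\deg K_F\le3\ell$. The branch
points on $C$ move with $t$, so this family is non-isotrivial by the theorem
of de Franchis. Its total space is birational to $C\times\BA^1$, with
$t=\beta-w^2$. This surface has a unique ruling, and $\beta(c)$ is the only
finite critical value of $t$ on the line over $c\in C$. Hence the family
determines $(C,\beta)$. Some value of $\deg K_F$ therefore occurs for
$\ell^{(1-o(1))\ell}$ non-isomorphic families, and (2) follows.
\end{proof}

\end{document}
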